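\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem*{MainEstimates}{Main Energy Estimates}
\newtheorem*{BlowupTheorem}{The Blow-up Theorem}
\newtheorem*{Remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathbb Y}
\newcommand{\D}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\OO}{\mathcal O}
\newcommand{\rr}{\mathsf r}
\newcommand{\xx}{\mathsf x}
\newcommand{\mm}{\mathbf m}
\newcommand{\ee}{\mathbf e}
\newcommand{\vv}{\mathbf v}
\newcommand{\cc}{\mathbf c}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Blow-up for Alfv\'en Waves]{On the finite-time blow-up for nonlinear Alfv\'en waves}
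\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In a strong constant magnetic field, Alfv\'en waves that are small in weighted norms exist globally and scatter. In this paper, we study what can happen outside this regime: We prove that the unforced three-dimensional ideal incompressible MHD system has solutions which start from smooth, compactly supported, arbitrarily $C^N$-small perturbations of a constant field and whose current and vorticity become unbounded in finite time. The magnetic field stays uniformly close to the constant up to the singular time, so it has neither null points nor closed lines. The proof is based on a cascade of waves that oscillate across the field lines and on weighted energy estimates with the sharp growth rate.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In a perfectly conducting fluid, the magnetic field lines are carried by the flow and behave like strings under tension. Their vibrations are the Alfv\'en waves \cite{Alfven}. If the fluid is incompressible and inviscid, the velocity $v$, the magnetic field $b$ and the total pressure $p$ obey the ideal MHD system on $\R^3$:
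\begin{equation}\label{MHD}
\begin{cases}
\D_tv+v\cdot\nabla v=-\nabla p+b\cdot\nabla b,\\
\D_tb+v\cdot\nabla b=b\cdot\nabla v,\\
\operatorname{div}v=\operatorname{div}b=0.
\end{cases}
\end{equation}
We study perturbations of the background field $B_0=e_3=(0,0,1)$. The Els\"asser variables $z_\pm=v\pm(b-B_0)$ satisfy
\begin{equation}\label{Els}
\D_tz_\pm\mp B_0\cdot\nabla z_\pm+z_\mp\cdot\nabla z_\pm=-\nabla p,\qquad\operatorname{div}z_\pm=0.
\end{equation}
If one family vanishes, the other travels without change of shape. All nonlinear effects therefore come from collisions of the two families.

\smallskip

We first recall the small data theory. Bardos, Sulem and Sulem \cite{BSS} proved global existence for data that are small in weighted H\"older norms. He, Xu and Yu \cite{HXY}, Cai and Lei \cite{CL}, and Wei and Zhang \cite{WZ} obtained results that also allow small dissipation; see \cite{JRZ} for a recent account. Li and Yu \cite{LY} proved that such a solution vanishes if its scattering fields do. Li \cite{Li} then showed that the scattering maps are local isomorphisms, and Duan and Li \cite{DL} gave rates of convergence to the scattering fields. In this theory the waves separate before they can distort each other much.

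This leaves a basic question: \emph{does every collision of smooth, localized Alfv\'en waves remain smooth, at least if the background field dominates?} It is a dynamical counterpart of Parker's problem \cite{Parker,PH} on the spontaneous formation of singular currents in fields without null points. Singularities of ideal MHD have been sought numerically \cite{Brachet}, among solutions of infinite energy \cite{GO}, and in one-dimensional models \cite{DY}. For the Euler equations, that is, for $b\equiv0$, blow-up from smooth data was established in 2026 by OpenAI \cite{OAI} (see also \cite{Zheng}), by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}, and in the axisymmetric class by Shao, Wei and Zhang \cite{SWZ}. A field that stays away from zero changes the problem. Besides the global theorems above, it gives local well-posedness below the Euler threshold, as shown by Giardi \cite{Giardi}. To our knowledge, no smooth finite-energy solution of \eqref{Els}, of any size, was known to break down.

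In this paper we answer the question in the negative.

\smallskip

To motivate the construction, we describe a simple example, which is not used in the proofs. Let $s$ be the parameter along a field line. A wave that oscillates rapidly across the field lines can have a tiny amplitude and still shear the fluid by a large amount $M\Psi(t,s)$. The amplitude $u$ of a second wave, of much higher frequency and suitably directed, then obeys roughly
\[
\D_t^2u-\D_s^2u=\frac{M}{1+M^2(1-\Psi)^2}\,u .
\]
The numerator comes from the Hessian of the pressure, and the denominator from the tilting of the second wave by the first. If $\Psi$ crosses the level $1$ transversally, this potential has little effect. Suppose instead that $\Psi$ almost comes to rest there: $1-\Psi\approx\delta|t|+|t|^3+s^4$ for $t\leqslant0$, where $\delta=M^{-1/2}G^{-1}$ and $1\ll\log G\ll\log M$. Then the potential is $G^2/t^2$ over a long range of $t$, and $u$ gains a factor of about $M^{G/4}$. This can exceed a very high power of the frequency of the second wave, which may thus start from an extremely small smooth seed. Two auxiliary waves will bring it to rest in the same way, so that the process can be repeated.

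Cascades of this kind go back to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CM,CMZ}. The idea of amplifying a wave and then returning its shear to zero appears in the work of Alp\"oge and Buckmaster \cite{AB} on the forced Boussinesq equations. Without a force it is used in \cite{SWZ}, following work of Chen, Hou and Xiang. Gevrey estimates with phase variables are used in \cite{OAI,SWZ}. Our waves are Lagrangian analogues of those of Craik and Criminale \cite{CC}, and their equation is a time-dependent version of the ballooning equation of plasma physics \cite{CHT}.

The magnetic field creates two new difficulties. First, the amplitudes solve wave equations along the field lines instead of ordinary differential equations. Second, the Euler constructions remove their errors through boundary value problems in time, which in \cite{OAI,ABC} rest on the coercivity of the second variation of the action. Magnetic tension makes this quadratic form indefinite on every time interval. We solve an initial value problem instead. The key point is that errors in a Gevrey class grow no faster than the amplified wave itself.

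\bigskip

We now introduce the notations needed for precise statements. We use the classical local theory \cite{Schmidt,CKS}: divergence free data in $H^\infty$ generate a unique maximal $H^\infty$ solution of \eqref{Els}, which depends smoothly on parameters and persists as long as $\nabla z_\pm$ are bounded. We work on $I=[-1,0]$, with data at $t=-1$, and we write
\[
y=(y_1,y_2,s),\qquad L_\pm=\D_t\pm\D_s,\qquad\Box=L_+L_-,\qquad\D=(\D_t,\D_s),\qquad[f]=(f,\D f,\Box f).
\]
Let $X_0$ be a volume-preserving diffeomorphism of $\R^3$ with $\D_sX_0=b(-1)\circ X_0$, and let $X(t)$ be $X_0$ followed by the flow of $v$. The field is frozen in, so $\D_tX=v\circ X$, $\D_sX=b\circ X$ and $\Box X=-\nabla p\circ X$. Hence $F=\nabla_yX$ satisfies
\begin{equation}\label{L}
\det F=1,\qquad H:=-(\Box F)F^{-1}\ \text{ is symmetric}.
\end{equation}
Moreover, $\nabla v\circ X=F_tF^{-1}$ and $\nabla b\circ X=F_sF^{-1}$. The relations \eqref{L} imply the vanishing of
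\[
\mathcal N(F)=\big(F^T\Box F-(\Box F)^TF,\ \Box\det F\big).
\]
A vector is \emph{horizontal} if it is orthogonal to $e_3$. For any invertible matrix function $F$ and a constant horizontal $m\neq0$, we define $H$ as in \eqref{L} and set
\[
\xi=F^{-T}m,\qquad n=\frac{\xi}{|\xi|},\qquad\Pi=\Id-n\otimes n,\qquad\rr(F,m)=\big(|\Pi H\Pi|+|L_+n||L_-n|\big)^{\frac12},
\]
with the operator norm for matrices. We call $\rr$ the \emph{growth rate} in the direction $m$.

Given horizontal unit vectors $m_1,\dots,m_d$ and frequencies $1=k_0<k_1<\dots<k_d$, let
\[
\Y_d=\R^3_y\times\mathbb T^d_\theta,\qquad D=\nabla_y+\sum_{j=1}^dk_jm_j\D_{\theta_j}.
\]
Thus $D$ is the gradient along the \emph{leaves} $\{\theta_j=\theta_j^0+k_jm_j\cdot y,\ 1\leqslant j\leqslant d\}\cong\R^3$. A \emph{datum} is a pair of smooth maps $X_0,X_1:\Y_d\to\R^3$, with $X_0-y$ and $X_1$ compactly supported, such that on each leaf $X_0$ is a volume-preserving diffeomorphism and $X_1\circ X_0^{-1}$ is divergence free. Solving \eqref{MHD} on each leaf with $(X,\D_tX)(-1)=(X_0,X_1)$ gives a \emph{solution on $\Y_d$}. It satisfies $X-y\in H^\infty(\Y_d)$, and $F=DX$ satisfies \eqref{L}. If the datum is odd in $(y,\theta)$, so is $X$, and $F$ is even.

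Let $\zeta\in\R^3\times\mathbb Z^d$ be the Fourier variable and $i\kappa(\zeta)$ the symbol of $D$. A matrix field $U\in L^2(\Y_d)$ is a \emph{gradient} if the rows of $\widehat U(\zeta)$ are parallel to $\kappa(\zeta)$. We let $P_j$ be the average over $\theta_{j+1},\dots,\theta_d$, and we define the Gevrey norms
\[
\|f\|_\Lambda=\big\|e^{(|\zeta|/\Lambda)^{1/2}}\widehat f\,\big\|_{L^2}.
\]

The first ingredient of the proof is the following stability theorem.

\begin{MainEstimates}
There is a universal constant $C_0$ with the following property. Let $0\leqslant d\leqslant6$, $\Lambda\geqslant C_0$, $\epsilon\leqslant\Lambda^{-C_0}$ and $k_j\geqslant\Lambda^{C_0}k_{j-1}$ for $1\leqslant j\leqslant d$. Let $\gamma:I\to[1,\Lambda]$ be nondecreasing, and put
\[
\Gamma(t)=\exp\Big(-\int_t^0\gamma\Big).
\]
Suppose that $F^a-\Id\in C^\infty(I;H^\infty(\Y_d))$ is a gradient and that, for all $t\in I$,
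\begin{enumerate}[(a)]
\item $\|[F^a-\Id]\|_\Lambda\leqslant\Lambda$ and $|\det F^a-1|\leqslant\frac14$;
\item $(2+|[P_0F^a]|)^{C_0}\leqslant\gamma(t)$, and $\rr(P_{j-1}F^a,m_j)\leqslant\gamma(t)+1$ for $1\leqslant j\leqslant d$;
\item $\|\mathcal N(F^a)\|_\Lambda\leqslant\epsilon\Gamma(t)$.
\end{enumerate}
If a datum satisfies $\|(DX_0,DX_1)-(F^a,F^a_t)(-1)\|_\Lambda\leqslant\epsilon\Gamma(-1)$, then its solution exists on $I$ and
\[
\big\|[F-F^a](t)\big\|_{\Lambda^{C_0}}\leqslant\Lambda^{C_0}\epsilon\,\Gamma(t).
\]
\end{MainEstimates}

\begin{Remark}
No constant multiplies $\gamma$ in the exponent. In the application, $\gamma$ is much smaller than the Lipschitz norm of the solution. Instabilities of the shear layers themselves require large modulation frequencies, and they cost only a small part of the Gevrey radius.
\end{Remark}

We can now state the main result.

\begin{BlowupTheorem}
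Let $\varepsilon>0$, $N\in\mathbb N$ and $0<\lambda<1$. There are divergence free data $z_\pm(0)\in C_c^\infty(\R^3)$ with $\|z_\pm(0)\|_{C^N}\leqslant\varepsilon$ such that the maximal solution $z_\pm\in C([0,T_*);H^\infty)$ of \eqref{Els} has $T_*<\infty$. Moreover,
\[
\sup_{0\leqslant t<T_*}\|z_\pm(t)\|_{C^\lambda}\leqslant\varepsilon,\qquad
\limsup_{t\to T_*}\|\curl b(t)\|_{L^\infty}=\limsup_{t\to T_*}\|\curl v(t)\|_{L^\infty}=+\infty.
\]
\end{BlowupTheorem}

\begin{Remark}
Since $|b-B_0|\leqslant\varepsilon$, every field line runs from $x_3=-\infty$ to $x_3=+\infty$ when $\varepsilon<1$. The data lie in all the weighted spaces of \cite{BSS,HXY,LY}. So the smallness assumed there cannot be dropped, and it cannot be replaced by smallness in any $C^N$. The scaling $z_\pm(Rt,Rx)$ also gives examples for which the amplitude, the support and the lifespan are all arbitrarily small.
\end{Remark}

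\begin{Remark}
We do not claim that the data are small in $H^N$ or that the blow-up is stable. The theorem also says nothing about the static form of Parker's problem.
\end{Remark}

In Section \ref{sec2} we prove the Main Energy Estimates and use them to turn formal superpositions of waves into exact solutions. In Section \ref{sec3} we construct the cascade and prove the Blow-up Theorem.

\section{The energy estimates for oscillating Alfv\'en waves}\label{sec2}
The letters $C$ and $c$ denote positive universal constants, and $\jb x=(1+x^2)^{1/2}$. On $\Y_d$, the symbol $\nabla$ stands for all $3+d$ coordinate derivatives.

\subsection{Preliminary estimates}
We write $f=\OO_\Lambda(A)$ if $\|f\|_{\Lambda^C}\leqslant\Lambda^CA$. Up to a change of $C$, this is equivalent to
\[
\|\nabla^jf\|_{L^2}\leqslant A\Lambda^{C(j+1)}(j!)^2\quad\text{for all }j\geqslant0,
\]
and it implies the same bounds in $L^\infty$. By the formulas of Leibniz and Fa\`a di Bruno, such bounds are stable under differentiation and products. They are also stable under multiplication by functions with the corresponding $L^\infty$ bounds for $A=1$, and by reciprocals and square roots of such functions if these exceed $\Lambda^{-C}$. We need two further facts.

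\begin{Lemma}\label{gevrey}
(i) If $\|f\|_{L^2}\leqslant A$ and $f=\OO_\Lambda(e^{\Lambda^C}A)$, then $f=\OO_\Lambda(A)$.

(ii) Let $\mathcal C$ be a divergence free vector field on $\Y_d$ with coefficients $\OO_\Lambda(A)$, where $A$ is below a sufficiently high power of $\Lambda^{-1}$. If $f=\OO_\Lambda(A')$, then its composition $e^{r\mathcal C}f$ with the flow of $\mathcal C$ is $\OO_\Lambda(A')$ for $0\leqslant r\leqslant1$.
\end{Lemma}
\begin{proof}
H\"older's inequality gives $\|f\|_{R^2\Lambda}\leqslant\|f\|_\Lambda^{1/R}\|f\|_{L^2}^{1-1/R}$. This yields (i), with $R$ a power of $\Lambda$.

For (ii), let $f_j(r)$ be the largest $L^2$ norm of a derivative of order $j$ of $e^{r\mathcal C}f$, and let $\mathcal C_i$ be the analogous $L^\infty$ norms of the coefficients. Then $f_j'\leqslant C\sum_{i=1}^j\binom ji\mathcal C_if_{j-i+1}$. Since $\binom ji\geqslant j-i+1$, the partial sums of $\sum\rho^jf_j/(j!)^2$ are nonincreasing as long as $-\rho'\geqslant C\sum\rho^i\mathcal C_i/(i!)^2$. We may take $\rho(r)=(2-r)\Lambda^{-C}$.
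\end{proof}

\begin{Lemma}[div-curl lemma]\label{divcurl}
Let $F-\Id\in H^\infty$ and $V\in L^2$ be gradients, with $\det F\geqslant\frac12$. Then
\[
\|V\|_{L^2}\leqslant(2+\|F\|_{L^\infty})^C\big(\|F^TV-V^TF\|_{L^2}+\|\tr(VF^{-1})\|_{L^2}\big).
\]
\end{Lemma}
\begin{proof}
Let $S=VF^{-1}$. Then
\[
\det F\big((\tr S)^2-\tr(S^2)\big)=\varepsilon_{ijk}\varepsilon_{pqr}F_{ip}V_{jq}V_{kr}.
\]
The right hand side has integral zero by Plancherel's theorem, because three values of $\kappa$ with sum zero are linearly dependent. For the constant part $\Id$ of $F$, the two values that occur are opposite. It remains to note that $\tr(S^TS)=\tr(S^2)+\frac12\sum(S_{ij}-S_{ji})^2$ and $F^TV-V^TF=F^T(S-S^T)F$.
\end{proof}

Suppose that a solution satisfies $[F-\Id]=\OO_\Lambda(1)$. We differentiate $\mathcal N(F)=0$ and apply the lemma to $V=\D_t^i\nabla^j\Box F$. By induction on $i$ and then on $j$, we obtain
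\begin{equation}\label{timeder}
\|\D_t^i\nabla^j(F-\Id)\|_{L^2\cap L^\infty}\leqslant\Lambda^{C(i,j)}.
\end{equation}

\smallskip

Next, let $F$ be any matrix function satisfying \eqref{L}, and let $m\ne0$ be horizontal. A \emph{wave} of $(F,m)$ is a vector function $u$ with
\begin{equation}\label{W}
\xi\cdot u=0,\qquad\Pi(\Box u+Hu)=0.
\end{equation}
In terms of $\mathbf a=F^{-1}u\perp m$, this reads
\begin{equation}\label{Wa}
\Box\mathbf a=-F^{-1}\Pi\big(L_+F\,L_-\mathbf a+L_-F\,L_+\mathbf a\big).
\end{equation}
This is a linear system in $(t,s)$ with speed of propagation one. All other variables are parameters.

Put $q=\xi\cdot(\Box u+Hu)$ and $\widetilde F=F+u\otimes m=(\Id+u\otimes\xi)F$. Then $\det\widetilde F=1$, and $\Box\widetilde F=-H\widetilde F+q|\xi|^{-2}\xi\otimes m$. It follows that, for any $m'$ and $\xi'=F^{-T}m'$,
\begin{equation}\label{lam}
\widetilde F^{-T}m'=\xi'-(u\cdot\xi')\xi,\qquad\widetilde H=H-q\,n\otimes n,\qquad\widetilde Fe_3=Fe_3.
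\end{equation}
In particular, $\widetilde F$ again satisfies \eqref{L}.

\begin{Lemma}\label{wavegevrey}
Let $F$ satisfy \eqref{L} and $[F-\Id]=\OO_\Lambda(1)$. Let $u$ be a wave whose Cauchy data at some time are $\OO_\Lambda(1)$. If $\|(u,\D u)(t)\|_{L^2}\leqslant\Lambda^CA(t)$ with $A(t)\geqslant e^{-\Lambda}$, then $[u](t)=\OO_\Lambda(A(t))$. If $F$ also satisfies \eqref{timeder}, then $|\D_t^i\nabla^ju|\leqslant\Lambda^{C(i,j)}A(t)$.
\end{Lemma}
\begin{proof}
We apply Gronwall's inequality to \eqref{Wa} in the norm $\sum\rho^j\|\nabla^j\cdot\|_{L^2}/(j!)^2$ with $\rho=\Lambda^{-C}$. This gives $[u]=\OO_\Lambda(e^{\Lambda^C})$, and Lemma \ref{gevrey}(i) applies. The time derivatives are recovered from \eqref{Wa}.
\end{proof}

We end this subsection with the estimate that explains the name of $\rr$.

\begin{Lemma}\label{waveenergy}
Let $F$ be invertible with $\rr(F,m)\leqslant\gamma(t)$, where $\gamma$ is monotone with values in $[1,\Lambda]$. Let $\xi\cdot a=0$ and $\Pi(\Box a+H^Ta)=f$. In either of the norms of $L^2$ and $L^\infty$, the quantity $\mathcal E=\max_\pm\|\Pi L_\pm a\|+\gamma\|a\|$ satisfies
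\[
\mathcal E(t)\leqslant\Lambda e^{|\int_{t_0}^t\gamma|}\mathcal E(t_0)+\Lambda\Big|\int_{t_0}^te^{|\int_{t'}^t\gamma|}\|f(t')\|\,dt'\Big|.
\]
\end{Lemma}
\begin{proof}
Let $a_\pm=\Pi L_\pm a=L_\pm a+(a\cdot L_\pm n)n$. Then $\Pi L_\mp a_\pm=f-\Pi H^Ta+(a\cdot L_\pm n)L_\mp n$. Since $a$ and $a_\pm$ are orthogonal to $n$, we have
\[
\big|L_\mp|a_\pm|\big|\leqslant\gamma^2|a|+|f|,\qquad\big|L_+|a|\big|\leqslant|a_+|.
\]
We integrate along the characteristic lines. If $\gamma$ decreases in the direction of integration, we apply Gronwall's inequality to $\mathcal E$. Otherwise we apply it to $\mathcal E/\gamma$.
\end{proof}

\subsection{The lowest order energy estimates}
We now assume the hypotheses of the Main Energy Estimates. Until the end of their proof, $\|\cdot\|$ is the $L^2$ norm and the constants $C$ are independent of $C_0$. Let $\mathcal L_F$ be the linearization of $\mathcal N$ at $F$. Put $\nu=\Lambda^{-C_0}$, and let $\mathcal S$ be the Fourier multiplier $\min\{1,\nu(1+|\zeta|)\}$.

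\begin{Proposition}\label{L2}
For a gradient $U\in C^\infty([-1,t];H^\infty)$, put
\[
e=\|\mathcal L_{F^a}U\|+\|\mathcal S[U]\|,\qquad\mathbf A(t)=\frac{\|(U,\D U)(-1)\|}{\Gamma(-1)}+\int_{-1}^t\frac e\Gamma.
\]
Then $\|[U](t)\|\leqslant\Lambda^C\big(\Gamma(t)\mathbf A(t)+\|\mathcal L_{F^a}U(t)\|\big)$.
\end{Proposition}
\begin{proof}
We write $F=F^a$ and $\Delta_j=P_j-P_{j-1}$.

\smallskip\noindent
\textbf{Step 1:} We reduce to sums of rank one matrices. Define
\[
U^\flat=P_0U+\sum_{j=1}^da_j\otimes m_j,\qquad a_j=(\Delta_jU)m_j,
\]
and define $F^\flat=P_0F+\sum u_j\otimes m_j$ in the same way. On the Fourier support of $\Delta_j$, we have $\kappa=lk_jm_j+O(k_{j-1}|\zeta|)$ with an integer $l\ne0$. Thus the sine of the angle between $\kappa$ and $m_j$ is at most $C\min\{1,\nu|\zeta|\}$. Since $U$ and $F-\Id$ are gradients,
\begin{equation}\label{flat}
\|[U-U^\flat]\|\leqslant C\|\mathcal S[U]\|,\qquad\|[F-F^\flat]\|_{L^\infty}\leqslant\nu\Lambda^C.
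\end{equation}
Also $\nu\|[U]\|\leqslant e$. Hence $h=\mathcal L_{F^\flat}U^\flat$ satisfies $\|h\|\leqslant\Lambda^Ce$.

\smallskip\noindent
\textbf{Step 2:} We show that the system for $U^\flat$ is triangular. For constant $m$, both $\det(F+u\otimes m)$ and $\mathcal N(F+u\otimes m)$ are affine in $u$, because $(u\otimes m)^T\Box(u\otimes m)$ is symmetric. Averaging over $\theta_d,\theta_{d-1},\dots$ in turn gives
\begin{equation}\label{avdet}
\det P_jF^\flat=P_j\det F^\flat,\qquad P_j\mathcal N(F^\flat)=\mathcal N(P_jF^\flat),\qquad\Delta_j\mathcal N(F^\flat)=\mathcal L_{P_{j-1}F^\flat}(u_j\otimes m_j).
\end{equation}
In particular, $\det P_jF\geqslant\frac12$. These identities hold for all fields of the form of $F^\flat$, so we may differentiate them in the direction $U^\flat$. Using \eqref{flat} again, we obtain
\begin{equation}\label{tri}
\mathcal L_{P_0F}P_0U=P_0h,\qquad\|\mathcal L_{P_{j-1}F}(a_j\otimes m_j)\|\leqslant\Lambda^C\big(e+\|[P_{j-1}U^\flat]\|\big).
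\end{equation}

\smallskip\noindent
\textbf{Step 3:} We prove by induction on $j$ that
\begin{equation}\label{ind}
\|(P_jU^\flat,\D P_jU^\flat)\|\leqslant\Lambda^C\Gamma\mathbf A,\qquad\|\Box P_jU^\flat\|\leqslant\Lambda^C(\Gamma\mathbf A+e).
\end{equation}
Let $\mathcal E=\|P_0U\|+\max_\pm\|L_\pm P_0U\|$. Lemma \ref{divcurl} and (b) give $\|\Box P_0U\|\leqslant\gamma\mathcal E+\Lambda^Ce$. Hence $\mathcal E'\leqslant(\gamma+1)\mathcal E+\Lambda^Ce$, which proves \eqref{ind} for $j=0$.

For $j\geqslant1$, let $\xi,\Pi,H$ belong to $(F_*,m)=(P_{j-1}F,m_j)$, and let $a=a_j$. A direct computation gives
\[
\mathcal L_{F_*}(a\otimes m)=(g\otimes m-m\otimes g,\ \Box\mathsf d),\qquad g=F_*^T(\Box a+H^Ta),\qquad\mathsf d=(\det F_*)\,\xi\cdot a.
\]
By \eqref{tri} and the induction hypothesis, both $\Pi(\Box a+H^Ta)$ and $\Box\mathsf d$ have norm at most $\Lambda^C(\Gamma\mathbf A+e)$. Since $\Gamma$ and $\mathbf A$ increase, integration along the characteristic lines gives $\|(\mathsf d,\D\mathsf d)\|\leqslant\Lambda^C\Gamma\mathbf A$. The vector $a-\mathsf d\,F_*m/\det F_*$ is orthogonal to $\xi$, and it solves the equation of Lemma \ref{waveenergy} with $\|f\|\leqslant\Lambda^C(\Gamma\mathbf A+e)$. That lemma, with the rate $\gamma+1$, gives the first bound in \eqref{ind}. The bounds on $\Pi(\Box a+H^Ta)$ and $\Box\mathsf d$ then give the second.

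\smallskip\noindent
\textbf{Step 4:} We return to $U$. By \eqref{flat}, we have $\|\Box(U-U^\flat)\|\leqslant Ce$. Thus $U-U^\flat$ and $\D(U-U^\flat)$ are bounded by $C\Gamma\mathbf A$, and $\|(U,\D U)\|\leqslant\Lambda^C\Gamma\mathbf A$. Finally, Lemma \ref{divcurl} with $V=\Box U$ yields $\|\Box U\|\leqslant\Lambda^C(\|(U,\D U)\|+\|\mathcal L_FU\|)$.
\end{proof}

\subsection{The higher order bounds and the end of the bootstrap argument}
Let $U=F-F^a$ on the interval of existence of the solution. Then
\[
\mathcal L_{F^a}U=-\mathcal N(F^a)-\mathcal Q,
\]
where each term of $\mathcal Q$ is quadratic or cubic in $[U]$ and contains at most one factor $\Box U$. Let $\Theta$ be a large power of $\Lambda$, to be fixed before $C_0$. For $R\geqslant\nu^{-1}$, we use the Fourier multipliers
\[
\mathcal W_t(\zeta)=\Big(1+\frac{|\zeta|}\Theta\Big)^5\exp\Big((1-t)\Big(\frac{\min\{|\zeta|,R\}}\Theta\Big)^{\frac12}\Big).
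\]
They have the following three properties.
\begin{enumerate}[(i)]
\item The exponent is subadditive and $5>\frac{3+d}2$. Thus $\|\mathcal W_t(fg)\|\leqslant\Theta^C\|\mathcal W_tf\|\|\mathcal W_tg\|$.
\item We have
\[
|\mathcal W_t(\zeta+\zeta')-\mathcal W_t(\zeta)|\leqslant\mathcal W_t(\zeta)(\mathcal W_t(\zeta')-1)\leqslant C\mathcal W_t(\zeta)\Big(\frac{|\zeta'|}\Theta\Big)^{\frac12}e^{3(|\zeta'|/\Theta)^{1/2}}.
\]
The coefficients of $\mathcal L_{F^a}$ are constants plus $\OO_\Lambda(1)$. By Young's inequality,
\[
\|\mathcal W_t\mathcal L_{F^a}U-\mathcal L_{F^a}\mathcal W_tU\|\leqslant\Lambda^C\Theta^{-\frac12}\|\mathcal W_t[U]\|.
\]
\item We have $\mathcal S\leqslant\nu^{1/4}(1+\min\{|\zeta|,R\})^{1/4}$. Thus $\mathcal S\mathcal W_t\leqslant C(\nu\Theta)^{\frac14}(t-t')^{-\frac12}\mathcal W_{t'}$ for $t'<t$.
\end{enumerate}
Define
\[
\mathbf Y(t)=\sup_{t'\leqslant t}\frac{\|\mathcal W_{t'}[U](t')\|}{\Gamma(t')},
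\]
and define $\mathbf Y_1$ in the same way with $(U,\D U)$ in place of $[U]$. Both are finite and continuous, and $\mathbf Y_1(-1)\leqslant\Lambda^C\epsilon$. We make the bootstrap assumption $\mathbf Y_1\leqslant\Lambda^{-C_0/2}$. For fixed $t$, we apply Proposition \ref{L2} to $\mathcal W_tU$ on $[-1,t]$. The singularity in (iii) is integrable, so
\[
\mathbf Y\leqslant\Lambda^C\epsilon+\Lambda^C\big(\Theta^{-\frac12}+(\nu\Theta)^{\frac14}+\Theta^C\mathbf Y_1\big)\mathbf Y.
\]
We choose $\Theta$ and then $C_0$ so that the coefficient of $\mathbf Y$ on the right is at most $\frac12$. Then $\mathbf Y\leqslant2\Lambda^C\epsilon$, which improves the bootstrap assumption for large $C_0$. Thus $F$ and $\D F$ stay bounded, and the solution exists on $I$. Letting $R\to\infty$ completes the proof of the Main Energy Estimates.

\medskip

We will use them in the following form. Let $X$ be an odd solution on $I\times\Y_d$, with $d\in\{0,3\}$ and $[F-\Id]=\OO_\Lambda(1)$. We adjoin three phases $\vartheta_1,\vartheta_2,\vartheta_3$ with horizontal directions $\mm_j$ and frequencies $k,k^2,k^3$. Consider
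\begin{equation}\label{Fj}
F^{(0)}=F,\qquad F^{(j)}=F^{(j-1)}+\cos\vartheta_j\,u_j\otimes\mm_j\quad(j=1,2,3),
\end{equation}
where $u_j$ is an even, compactly supported wave of $(F^{(j-1)},\mm_j)$ that does not depend on $\vartheta_j,\dots,\vartheta_3$. We allow $\Lambda^{-1}\leqslant|\mm_j|\leqslant\Lambda$, since the length of $\mm_j$ can be moved into $u_j$.

\begin{Corollary}\label{realize}
Let $\gamma$ and $\Gamma$ be as in the Main Energy Estimates. Suppose that all ratios of consecutive frequencies exceed a sufficiently high power of $\Lambda$, that $k_d\leqslant k^{1/100}$, and that
\[
[u_j]=\OO_\Lambda\big(\min\{1,k^{1/100}\Gamma\}\big).
\]
Suppose that $F^{(3)}$ satisfies (b) with $\gamma$ in place of $\gamma+1$, and that either $\Gamma(-1)\leqslant k^{-10}$ or $u_1=u_2=0$. Then there is an odd solution $X'$ on $I\times\Y_{d+3}$ with
\begin{equation}\label{real}
[F'-F^{(3)}]=\OO_\Lambda(k^{-\frac12}\Gamma),\qquad|X'-X|+|\D(X'-X)|\leqslant k^{-\frac13}\Gamma.
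\end{equation}
If the $u_j$ are supported in $|y|\leqslant R_0$, then the data of $X'$ and $X$ agree for $|y|\geqslant R_0$.
\end{Corollary}
\begin{proof}
We may assume $|\mm_j|=1$. Let $Z=\sum k^{-j}\sin\vartheta_j\,u_j$ and $F^a=F+DZ$. Then $[F^a-F^{(3)}]=\OO_\Lambda(k^{-9/10}\Gamma)$, and $F^{(3)}$ satisfies \eqref{L}. So (a), (b) and (c) hold with $\epsilon=k^{-1/2}$ and a power of $\Lambda$ in place of $\Lambda$.

To construct the datum, we use the field
\[
\cc=D\times\sum_jk^{-2j}\cos\vartheta_j\,\mm_j\times\mathbf a_j,\qquad\mathbf a_j=(F^{(j-1)})^{-1}u_j\perp\mm_j.
\]
It is odd, it satisfies $D\cdot\cc=0$, and its main part is $\sum k^{-j}\sin\vartheta_j\,\mathbf a_j$. From now on everything is evaluated at $t=-1$. Put $\mathcal C=\cc\cdot D$ and
\begin{equation}\label{datum}
X_0'=e^{\mathcal C}X_0,\qquad X_1'=e^{\mathcal C}(X_1+F\cc_t).
\end{equation}
This is an odd datum, because the flow of $\mathcal C$ preserves each leaf and its volume. By Taylor's formula, $(X_0',X_1')$ equals $(X_0+F\cc,X_1+\D_t(F\cc))$ up to integrals of $e^{r\mathcal C}\mathcal C$ applied to $F\cc$, $F_t\cc$ and $F\cc_t$.

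We estimate these remainders by Lemma \ref{gevrey}(ii). If $\Gamma(-1)\leqslant k^{-10}$, their $D$-gradients are $\OO_\Lambda(k^5\Gamma^2)$. If $u_1=u_2=0$, then $\cc=\OO_\Lambda(k^{-3})$ and $\mm_3\cdot\cc=\OO_\Lambda(k^{-4})$, so $\mathcal C$ has coefficients $\OO_\Lambda(k^{-1})$. In both cases the $D$-gradients are $\OO_\Lambda(k^{-9/10}\Gamma)$. The same bound holds for $D(F\cc-Z)$ and its time derivative, because $F\mathbf a_j-u_j$ is quadratic in the waves in the first case and vanishes in the second.

The Main Energy Estimates now give the first bound in \eqref{real}. For the second, we apply $\|f\|_{L^\infty}\leqslant C\|\nabla f\|_{L^2\cap L^\infty}$ on each leaf to $X'-X-Z$ and to its derivatives in $t$ and $s$.
\end{proof}

\section{The proof of the blow-up theorem}\label{sec3}

\subsection{The returning waves and the prepared solutions}
We first study \eqref{W} and \eqref{lam} for planar vectors that depend only on a time $\tau\leqslant0$. Let $\ee_1,\ee_2$ be an orthonormal basis of the plane. For given constants $c_1,c_2,c_3$, we start from
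\[
\xi_i=(1,-c_i),\qquad W_i=\xi_i^\perp=(c_i,1),\qquad H=-\ee_2\otimes\ee_2.
\]
For $j=1,2,3$ in turn, we add a wave $\psi_jW_j$ and update the $\xi_i$ and $H$ by \eqref{lam}. This replaces $W_i$ by $W_i+(c_i-c_j)\psi_jW_j$. It preserves the relations $\xi_j\cdot W_i=c_i-c_j$ and $W_i''+HW_i=-\ee_2$. Hence the equation for the $j$-th wave and its coefficient $q$ are
\begin{equation}\label{model}
(|W_j|^2\psi_j')'=(W_j\cdot\ee_2)\psi_j,\qquad q_j=\xi_j\cdot(2\psi_j'W_j'-\psi_j\ee_2),
\end{equation}
where $W_j$ and $\xi_j$ include the first $j-1$ waves. The coefficients converge exponentially as $\tau\to-\infty$. So for each $\alpha\in\R^3$ there are unique solutions with $e^{-\tau/\jb{c_j}}\psi_j(\tau;\alpha)\to\alpha_j$, and they are smooth in $(\tau,\alpha)$. We call this the \emph{model} with amplitudes $\alpha$.

\begin{Lemma}[Return lemma]\label{return}
There are distinct $c_1,c_2,c_3$ and $\alpha^*\in\R^3$ with the following properties. The map $\mathcal R(\alpha)=(\psi_3,\psi_3',\psi_3'')(0;\alpha)$ takes the value $(1,0,0)$ at $\alpha^*$, and its derivative there is invertible. For $\alpha=\alpha^*$, we have $\psi_3,\psi_3'>0$ on $(-\infty,0)$, $\psi_3'''(0)>0$ and $q_3(0)<0$.
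\end{Lemma}
\begin{proof}
Take $(c_1,c_2,c_3)=(0,A,-A)$ with $A$ large, so that $\psi_1=\alpha_1e^\tau$. Put $a=-A\alpha_1$, $\rho=2A\psi_2$ and $T=\tau/A$. Then
\[
W_2=(A,1-ae^{AT}),\qquad W_3=(-A(1+\rho),h),\qquad h=1-\rho+ae^{AT}(1+\rho).
\]
With $\mathsf w=(1+\rho)^2+A^{-2}h^2$, the equations \eqref{model} become
\[
\big((1+A^{-2}(1-ae^{AT})^2)\rho_T\big)_T=(1-ae^{AT})\rho,\qquad(\mathsf w\psi_{3,T})_T=h\psi_3.
\]
We use $(a,\rho_0)$ near $(\frac12,3)$ as parameters, where $\rho_0=\rho(0)$. For $A=\infty$, the equations are $\rho_{TT}=\rho$ and $((1+\rho)^2\psi_{3,T})_T=(1-\rho)\psi_3$. They have the explicit solutions
\[
\rho=\rho_0e^T,\qquad\psi_3=\frac{\rho(3+\rho)}{(1+\rho)^2},\qquad\mathsf P:=\frac{\mathsf w\psi_{3,T}}{\psi_3}=\frac{(1+\rho)(3-\rho)}{3+\rho}.
\]
In general, $\mathsf P$ solves the Riccati equation $\mathsf P_T=h-\mathsf P^2/\mathsf w$ and issues from its exponentially attracting equilibrium at $T=-\infty$. The same is true of the analogous quotient for $\rho$. Since $e^{AT}\to0$ in $L^1(-\infty,0)$, Gronwall's inequality shows that $\rho$, $\rho_T$ and then $\mathsf P$ converge to the functions above. The convergence is uniform on $T\leqslant0$, and it holds with one derivative in $(a,\rho_0)$. Therefore
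\[
\big(\mathsf P(0),h(0)\big)\longrightarrow\Big(\frac{(1+\rho_0)(3-\rho_0)}{3+\rho_0},\ 1-\rho_0+a(1+\rho_0)\Big)\quad\text{in }C^1.
\]
The limit has a nondegenerate zero at $(\frac12,3)$. We fix a large $A$ and a nearby nondegenerate zero of $(\mathsf P(0),h(0))$, and we normalize $\psi_3(0)=1$. Then $\psi_3>0$ and $\psi_3'(0)=\psi_3''(0)=0$. The map $\alpha\mapsto(a,\rho_0,\psi_3(0))$ has a triangular Jacobian with nonzero diagonal. So the derivative of $\mathcal R$ is invertible.

For $T\leqslant-\frac12$, we have $\mathsf P>0$ by the convergence. On $[-\frac12,0]$, the function $ae^{AT}(\rho+1)/(\rho-1)$ has a positive derivative, and it equals $1$ at $T=0$. Thus $h<0$ on $[-\frac12,0)$ and $h_T(0)>0$. So $\mathsf w\psi_{3,T}$ decreases to $0$ on this interval, and $\psi_3'''(0)>0$. Finally, $q_3(0)=-A(1+\rho_0)$.
\end{proof}

From now on, the $c_j$ and $\alpha^*$ are universal constants. For a large parameter $\mu$, we set
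\[
K=e^\mu,\qquad M=e^{\mu^6},\qquad\delta=M^{-\frac12}e^{-\mu^2}.
\]
The variables $\omega=(y_1,y_2,\theta)$ label the field lines. The norms $C^j$ below refer to $(t,s)\in I\times\R$ at fixed $\omega$. The \emph{origin} is the point $(t,s,\omega)=0$.

\begin{Definition}\label{prepared}
An odd solution on $I\times\Y_3$ with frequencies $k,k^2,k^3$ is \emph{$(\mu,\Lambda,k)$-prepared} if the following conditions hold.
\begin{enumerate}[(P1)]
\item $\mu^7\leqslant\log\Lambda$, $(\log\Lambda)^{14}\leqslant\log k\leqslant K$, and $\|[F-\Id]\|_\Lambda\leqslant\Lambda$ on $I$.
\item There are a solution $\bar F$ of \eqref{L}, a horizontal vector $m$, a wave $\eta$ of $(\bar F,m)$ and a function $\chi(\omega)$ such that, for all $\omega$,
\[
\|F-\bar F-M\chi\,\eta\otimes m\|_{C^{20}}\leqslant k^{-\frac14},\qquad\|(\bar F,\eta)\|_{C^{20}}\leqslant K.
\]
The pair $(\bar F,\eta)$ is even and independent of $\theta_3$. The function $\chi$ has mean zero in $\theta_3$, and $|\chi|\leqslant\chi(0)=1$. Where $\chi\neq0$, the pair $(\bar F,\eta)$ differs from its value at $\omega=0$ by at most $M^{-2}$ in $C^2$.
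\item There is a horizontal $m'$ with $|m|,|m'|\leqslant K$ and $|m\times m'|\geqslant K^{-1}$ such that the functions
\[
\Psi=\eta\cdot\bar F^{-T}m',\qquad q=\bar F^{-T}m\cdot(\Box\eta+\bar H\eta)
\]
satisfy $\Psi=1$, $\Psi_t=\delta$, $\Psi_{tt}=\Psi_{ss}=\Psi_{tss}=0$ and $q\geqslant K^{-1}$ at the origin.
\item The function $\Phi=1-\Psi|_{\omega=0}$ satisfies $\delta|t|+K^{-1}\min\{1,|t|^3+s^4\}\leqslant\Phi\leqslant\frac32$ on $I\times\R$.
\end{enumerate}
\end{Definition}

In the next three subsections, we fix a prepared solution with $\mu$ above a universal constant. The symbol $o(1)$ refers to $\mu\to\infty$ and is uniform among all prepared solutions.

\subsection{The growth rates along the field lines}
Let $\xi=\bar F^{-T}m$, and write $\bar F^{-T}m'=\xi^*+\beta\xi$ with $\xi^*\perp\xi$. Let $n$ and $n^*$ be the directions of $\xi$ and $\xi^*$, and let $\varkappa=|\xi|/|\xi^*|$. The lengths of $\xi$ and $\xi^*$ lie between $K^{-C}$ and $K^C$. A subscript $0$ on these quantities and on $q$ denotes the value at the origin. We define
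\[
\gamma_0=(Mq_0)^{\frac12},\qquad G=\frac{\gamma_0}{M\delta\varkappa_0},\qquad\ell=M^{-\frac14}G^{-2},\qquad\mm_j=\frac{m'+(M-\beta_0-c_j/\varkappa_0)m}{|\xi_0^*|}.
\]
Then $\log G=\mu^2+O(\mu)$. So every fixed power of $K$ is much smaller than $G$, and every fixed power of $G$ is much smaller than $M$. Also $M\leqslant\Lambda$ and $\log\Lambda\leqslant K$.

Let $\widetilde F=\bar F+M\chi\eta\otimes m$. By \eqref{lam},
\begin{equation}\label{slope}
\begin{gathered}
\widetilde F^{-T}\mm_j=\frac{|\xi^*|}{|\xi_0^*|}(n^*+\xx_jn),\qquad\widetilde H=\bar H-M\chi q\,n\otimes n,\\
\xx_j=\varkappa\big(\beta-\beta_0-c_j/\varkappa_0+M(1-\chi\Psi)\big).
\end{gathered}
\end{equation}
Near the origin, we will approximate the slope $\xx_j$ and the growth rate by
\[
x_j(t)=-c_j+\frac{\gamma_0|t|}G,\qquad\gamma_j(t)=\frac{\gamma_0}{\jb{x_j(t)}}\qquad(j=1,2,3).
\]
With a large universal constant $C_*$, we define the nondecreasing function
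\[
\gamma(t)=\begin{cases}
G\max\{1,M^{-\frac12}|t|^{-3}\},&|t|>M^{-\frac14},\\
(1+G^{-\frac13})G/|t|,&G^2/\gamma_0<|t|\leqslant M^{-\frac14},\\
C_*\min\{\gamma_0,G/|t|\},&|t|\leqslant G^2/\gamma_0.
\end{cases}
\]
In the middle range, $\gamma_j=(1+O(G^{-1}))G/|t|$. Direct integration then gives
\begin{equation}\label{budget}
\int_{-1}^{-\ell}\gamma+\int_{-\ell}^0|\gamma-\gamma_j|\leqslant CG\mu^2,\qquad\frac15G\mu^6\leqslant\int_{-\ell}^0\gamma\leqslant G\mu^6.
\end{equation}
The first quantity measures our losses and the second our gain.

\begin{Lemma}\label{rate}
We have $\rr(F,\mm_j)\leqslant\gamma(t)-1$ on all of $I\times\Y_3$.
\end{Lemma}
\begin{proof}
By (P1) and (P2), replacing $F$ by $\widetilde F$ changes $\rr$ by less than $1$. Where $\chi=0$, we have $\rr\leqslant K^C$, which suffices. Where $\chi\ne0$, (P2) and (P4) give
\[
1-\chi\Psi\geqslant\min\{\Phi,\tfrac12\}-K^CM^{-2},\qquad\text{hence}\qquad\jb{\xx_j}\geqslant K^{-C}(1+M\Phi).
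\]
Since $\Phi$ is even in $s$, Taylor's formula, (P3) and (P4) give
\[
|\D\Phi|\leqslant\delta+K^C\min\{1,t^2+|s|^3\}\leqslant\delta+K^C\Phi^{\frac23}.
\]
It follows that
\[
|\D\xx_j|\leqslant K^C\big(M\delta+M^{\frac13}\jb{\xx_j}\big)\leqslant K^CG^{-1}\gamma_0\jb{\xx_j}.
\]
The direction of $n^*+\xx_jn$ has derivatives bounded by $K^C+|\D\xx_j|/\jb{\xx_j}^2$. The component of $n$ orthogonal to it has length $\jb{\xx_j}^{-1}$. Thus \eqref{slope} yields
\[
\rr\leqslant K^C+\frac{(M|q|)^{\frac12}+K^CG^{-1}\gamma_0}{\jb{\xx_j}}.
\]
We distinguish three cases.

\textbf{Case 1:} $|t|>M^{-1/4}$. Here $\Phi\geqslant K^{-1}|t|^3$, so $\rr\leqslant K^C(1+M^{-1/2}|t|^{-3})$.

\textbf{Case 2:} $|s|\geqslant M^{-1/8}$. Here $\Phi\geqslant K^{-1}M^{-1/2}$, so $\rr\leqslant K^C$.

\textbf{Case 3:} $|t|\leqslant M^{-1/4}$ and $|s|<M^{-1/8}$. Here $q/q_0$ and $\varkappa/\varkappa_0$ are $1+O(M^{-1/9})$, and $\xx_j\geqslant(1-CM^{-1/9})\gamma_0|t|/G-C$. Hence $\rr\leqslant K^C+(1+G^{-1/2})G/|t|$ if $|t|>G^2/\gamma_0$, and $\rr\leqslant C\min\{\gamma_0,G/|t|\}$ otherwise.

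In each case the bound is at most $\gamma-2$.
\end{proof}

\subsection{The amplification of the new waves}
We use the rescaled variables $\tau=\gamma_0t$ and $\sigma=s/\ell$, and we put $t_1=-G^{1/4}/\gamma_0$. We place the model in the plane spanned by $\ee_1=n_0^*$ and $\ee_2=n_0$. All cut-off functions below are even, take values in $[0,1]$, equal $1$ at $0$, and are rescalings of fixed functions of Gevrey class $2$. Let $\chi_0(\omega)$ be a cut-off supported in $|\omega|\leqslant\Lambda^{-C_1}$, where $C_1$ is a large universal constant.

\begin{Proposition}\label{amplify}
Let $\alpha_j(\sigma)$, $j=1,2,3$, range over a fixed bounded finite-dimensional family of even Gevrey-2 functions supported in $[-1,1]$. There are waves $u_j$ as in \eqref{Fj}, supported in $|y|\leqslant2$ and depending continuously on these functions, such that
\begin{enumerate}[(i)]
\item $\rr(F^{(j-1)},\mm_j)\leqslant\gamma(t)$ everywhere;
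\item $[u_j]=\OO_\Lambda(\min\{1,e^{CG\mu^2}\Gamma\})$ on $I$, and $[u_j]=\OO_\Lambda(e^{-cG^{1/4}})$ for $t\leqslant t_1$;
\item for $t\geqslant t_1$, we have $u_j=\psi_jW_j+o(1)e^{c\tau}$, together with $20-3j$ derivatives in $(\tau,\sigma)$. Here the model has the amplitudes $\chi_0\alpha_i(\sigma)\cos\vartheta_i$ for $i<j$, and $\chi_0\alpha_j(\sigma)$ for $i=j$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We argue by induction on $j$. We prescribe the data of $u_j$ at $t=-\ell$, with support in $|\sigma|\leqslant1$ and $\omega\in\operatorname{supp}\chi_0$. For $t\geqslant-\ell$, the wave is then supported in
\[
\Omega=\{-\ell\leqslant t\leqslant0,\ |\sigma|\leqslant2,\ |\omega|\leqslant\Lambda^{-C_1}\}.
\]

\smallskip\noindent
\textbf{Step 1:} We compute the coefficients. By \eqref{timeder} and (P2), on $\Omega$ the matrix $F$ differs from $\widetilde F|_{\omega=0}$ by at most $\Lambda^{C-C_1}$ in $C^{20}$. For $t\leqslant t_1$, the induction hypothesis and Lemma \ref{wavegevrey} show that $F^{(j-1)}-F$ is smaller in $C^{20}$ than any fixed power of $\Lambda^{-1}$. For large $C_1$, these differences are absorbed in all the error terms below.

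On $\Omega\cap\{\omega=0\}$, condition (P3) gives $\Phi=\delta|t|+\frac16\Psi_{ttt}(0)|t|^3+O(K^C\ell^4)$. We have $M\ell^4=G^{-8}$ and $\ell^2/\delta\leqslant K^CG^{-3}$. Therefore
\begin{equation}\label{window}
\xx_j=x_j+O(G^{-2}\jb{x_j}),\qquad\Big(\frac q{q_0},\frac{|\xi^*|}{|\xi_0^*|},n^*,n\Big)=(1,1,\ee_1,\ee_2)+O(G^{-2}).
\end{equation}
Moreover, $\gamma_j^{-1}\leqslant C(\gamma_0^{-1}+|t|/G)\leqslant C\ell/G$. So the error bounds in \eqref{window} persist under $\gamma_j^{-l}\D_t^l\D_\sigma^i$ for $i+l\leqslant18$.

Let $\hat b$ be the direction of $Fe_3=F^{(j-1)}e_3$. Let $w$ be the unit vector orthogonal to $\hat b$ and to $(F^{(j-1)})^{-T}\mm_j$, oriented so that it is close to $(n-\xx_jn^*)/\jb{\xx_j}$ for $t\leqslant t_1$. We write $u_j=E\vv$, where $E=(w,\hat b)$ and $\vv\in\R^2$. Then \eqref{W} becomes
\begin{equation}\label{frame}
\Box\vv=-E^T(\Box E+HE)\vv-E^TL_+E\,L_-\vv-E^TL_-E\,L_+\vv.
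\end{equation}
The first diagonal entry of $-E^T(\Box E+HE)$ is $V=-w\cdot Hw+L_+w\cdot L_-w$. The vectors $\hat b$ and $H\hat b=-\Box(Fe_3)/|Fe_3|$ are $O(K^C)$, together with their derivatives. By the symmetry of $H$ and by differentiating $w\cdot\hat b=0$, all other coefficients in \eqref{frame} are $O(K^C(1+|\D w|))$, and those of $L_\pm\vv$ are $O(K^C)$.

For $t\leqslant t_1$, \eqref{slope} and \eqref{window} give $|\D w|\leqslant C\gamma_j/G$ and $V=(1+O(G^{-2}))\gamma_j^2$. Thus, on $\Omega\cap\{t\leqslant t_1\}$,
\begin{equation}\label{outer}
\Box\vv=\gamma_j^2\operatorname{diag}(1,0)\vv+O(G^{-2})\gamma_j^2\vv+O(G^{-2})\gamma_j\D\vv,
\end{equation}
with the same bounds for $18$ derivatives of the coefficients in $\sigma$.

For $t\geqslant t_1$, we have $x_j=-c_j+O(G^{-3/4})$. So $F^{-T}\mm_i$ and the matrix $\gamma_0^{-2}H$ of $F$ agree with the starting values of the model up to $O(G^{-3/4})$. We use \eqref{lam} and (iii) for the earlier waves. On $\Omega\cap\{t\geqslant t_1\}$, we obtain
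\begin{equation}\label{inner}
\gamma_0^{-2}\Box\vv=\operatorname{diag}(V_j,0)\vv+\big(O(G^{-\frac34})+o(1)e^{c\tau}\big)\vv+O(G^{-2})\gamma_0^{-1}\D\vv,
\end{equation}
with the same bounds for $21-3j$ derivatives of the coefficients in $(\tau,\sigma)$. Here $V_j=\jb{c_j}^{-2}+O(e^{c\tau})$ is the potential of the model, so that $(\psi_j|W_j|)''=V_j\psi_j|W_j|$. The same comparison with the model gives $\rr(F^{(j-1)},\mm_j)\leqslant C\gamma_0$ on this set, with $C$ independent of $C_*$. Everywhere else, $F^{(j-1)}-F$ is zero or negligible. Hence (i) follows from Lemma \ref{rate} when $C_*$ is large.

\smallskip\noindent
\textbf{Step 2:} We solve on $[-\ell,t_1]$. Let $\|\cdot\|$ be the $C^{20-3j}$ norm in $\sigma$. For a positive decreasing function $g(t)$, integration along the characteristic lines gives
\begin{equation}\label{adj}
\frac d{dt}\mathcal E_g(f)\leqslant g\|\Box f\|-g''\|f\|,\qquad\mathcal E_g(f):=g\max_\pm\|L_\pm f\|-g'\|f\|.
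\end{equation}
The functions $g_\pm=\gamma_j^{-1/2}\exp(\pm\int_{t_1}^t\gamma_j)$ satisfy
\[
g_\pm'=\pm(1+O(G^{-1}))\gamma_jg_\pm,\qquad g_\pm''=(1+O(G^{-2}))\gamma_j^2g_\pm.
\]
Let $\vv^0=g_+\chi_0\alpha_j(\sigma)(1,0)$. Since $\ell^{-1}\leqslant C\gamma_j/G$, this solves \eqref{outer} with an error $O(G^{-2}\gamma_j^2g_+)$. Let $\vv$ be the exact solution with the same Cauchy data at $t=-\ell$. By \eqref{adj}, the quantity $\mathcal E=\mathcal E_{g_-}(\vv-\vv^0)$ obeys $\mathcal E'\leqslant CG^{-2}\gamma_j(\mathcal E+1)$. So $\mathcal E\leqslant CG^{-1}\mu^6=o(1)$ by \eqref{budget}. This means that
\[
\|\vv-\vv^0\|+\gamma_j^{-1}\|\D(\vv-\vv^0)\|=o(1)g_+.
\]
We now multiply $\vv$ by the constant $\jb{c_j}e^{\gamma_0t_1/\jb{c_j}}/g_+(t_1)$. This defines $u_j$. Its data are even and $\OO_\Lambda(1)$.

\smallskip\noindent
\textbf{Step 3:} We solve on $[t_1,0]$. Let $g=\gamma_0^{-1}e^{-\tau/\jb{c_j}}$ and $\mathcal E=\mathcal E_g(\vv-(\psi_j|W_j|,0))$. By our normalization, $\mathcal E(t_1)=o(1)$. Since $\gamma_0\ell\geqslant G$, \eqref{inner} and \eqref{adj} give
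\[
\frac{d\mathcal E}{d\tau}\leqslant C(e^{c\tau}+G^{-\frac34})\mathcal E+CG^{-\frac34}+o(1)e^{c\tau}.
\]
The interval has length $G^{1/4}$ in $\tau$, so $\mathcal E=o(1)$ throughout. The higher derivatives in $\tau$ are recovered from \eqref{inner}. This proves (iii).

\smallskip\noindent
\textbf{Step 4:} We prove (ii). Steps 2 and 3 give $|(u_j,\D u_j)|\leqslant\Lambda^C\exp(-\int_t^0\gamma_j)$ for $t\geqslant-\ell$. For $t\leqslant-\ell$, we apply Lemma \ref{waveenergy} backwards in time and use (i). This gives
\[
|(u_j,\D u_j)|\leqslant\Lambda^C\exp\Big(\int_{-1}^{-\ell}\gamma-\int_{-\ell}^0\gamma_j\Big).
\]
The support of $u_j$ lies in $|y|\leqslant2$ by the finite speed of propagation. Now (ii) follows from \eqref{budget} and Lemma \ref{wavegevrey}.
\end{proof}

\subsection{The construction of the next prepared solution}
We fix cut-offs $\varphi$ and $\widetilde\varphi$ supported in $[-1,1]$, such that $\varphi(\sigma)=1-\sigma^4$ near $0$, $\varphi<1$ away from $0$, and $\widetilde\varphi=1$ on $\operatorname{supp}\varphi$. The new parameters are
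\begin{equation}\label{next}
\mu_+=(\log\Lambda)^2,\qquad\Lambda_+=k^4,\qquad k_+=\exp(G\mu^3),
\end{equation}
and $K_+,M_+,\delta_+$ are determined by $\mu_+$. The numerical conditions in (P1) are reproduced, since
\[
\mu_+^7\leqslant\log k\leqslant\log\Lambda_+,\qquad(\log\Lambda_+)^{14}\leqslant(4K)^{14}\leqslant\log k_+\leqslant\Lambda\leqslant K_+.
\]
Every fixed power of $\Lambda$ is smaller than $K_+$, and every fixed power of $M_+$ is smaller than $k$.

\begin{Proposition}\label{step}
There is a $(\mu_+,\Lambda_+,k_+)$-prepared solution $X_+$ such that, on the leaves through $0$,
\begin{equation}\label{incr}
|X_+-X|+|\D(X_+-X)|\leqslant k_+^{-\frac13}\Gamma,\qquad|\nabla_y^i[F_+-F]|\leqslant C(i)k_+^{4i+1}\Gamma\quad(i\geqslant0),
\end{equation}
and the data of $X_+$ and $X$ agree for $|y|\geqslant2$. Here $\Gamma(t)\leqslant k_+^{-\mu^3/5}$ for $t\leqslant-\ell$.
\end{Proposition}
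\begin{proof}
\textbf{Step 1:} We choose the amplitudes. For $(a,a')\in\R^3\times\R^3$ near $(\alpha^*,0)$, we apply Proposition \ref{amplify} with
\[
\alpha_j(\sigma)=(a_j+a_j'\sigma^2)\widetilde\varphi(\sigma)\quad(j=1,2),\qquad\alpha_3(\sigma)=(a_3+a_3'\sigma^2)\varphi(\sigma).
\]
We define
\[
\bar F_+=F^{(2)},\qquad\eta_+=u_3,\qquad m_+=-\mm_3,\qquad m_+'=\frac{\mm_2}{c_3-c_2}.
\]
On the line $(\omega,\vartheta)=0$ and for $t\geqslant t_1$, part (iii) gives $\Psi_+=\psi_3(\tau;\alpha(\sigma))+o(1)$, with five derivatives in $(\tau,\sigma)$. Consider the six numbers $\D_\tau^i\Psi_+$ and $\D_\tau^i\D_\sigma^2\Psi_+$, $i=0,1,2$, at the origin. They are continuous in $(a,a')$, and they converge uniformly to $(\mathcal R(a),2\,d\mathcal R(a)a')$. By Lemma \ref{return}, this limit is a local diffeomorphism at $(\alpha^*,0)$. By Brouwer's theorem, we can choose $(a,a')=(\alpha^*,0)+o(1)$ so that the six numbers are exactly $(1,\delta_+/\gamma_0,0,0,0,0)$.

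\smallskip\noindent
\textbf{Step 2:} We check (P3) and (P4). At the origin, $q_+=\gamma_0^2(-q_3(0;\alpha^*)+o(1))\geqslant1$, and
\[
|\bar F_+(m_+\times m_+')|=|\bar F_+^{-T}m_+\times\bar F_+^{-T}m_+'|=1+o(1).
\]
Together with Step 1, this gives (P3). Since $\Phi_+$ is even in $\sigma$, Taylor's formula gives
\begin{equation}\label{taylor}
\Phi_+=\delta_+|t|+\big(\tfrac16\psi_3'''(0)+o(1)\big)|\tau|^3+(1+o(1))\sigma^4+O(\tau^4+\tau^2\sigma^2+|\tau|\sigma^4+|\sigma|^5).
\end{equation}
We have $\tau^2\sigma^2\leqslant|\tau|^{1/2}(|\tau|^3+\sigma^4)$. Thus $\Phi_+\geqslant\delta_+|t|+c(|\tau|^3+\sigma^4)$ in a fixed neighborhood of $(\tau,\sigma)=0$. Outside it, and for $t\geqslant t_1$, we have $\Phi_+=1-\varphi(\sigma)\psi_3(\tau;\alpha^*)+o(1)\in[c,\frac32]$ by Lemma \ref{return}. For $t\leqslant t_1$, part (ii) gives $\Phi_+=1+o(1)$. Since $|\tau|\geqslant|t|$ and $|\sigma|\geqslant|s|$, (P4) follows.

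\smallskip\noindent
\textbf{Step 3:} We construct the solution. Let $\chi_1$ be a cut-off supported in $|(\omega,\vartheta_1,\vartheta_2)|\leqslant M_+^{-3}$, and put $\chi_+=\chi_1\cos\vartheta_3$. In \eqref{Fj}, we replace $u_3$ by the wave $-M_+\chi_1u_3$. Then
\[
F^{(3)}=\bar F_++M_+\chi_+\,\eta_+\otimes m_+.
\]
We apply Corollary \ref{realize} with $(M_+,k_+)$ in place of $(\Lambda,k)$. The frequency ratios are at least $k$, and $k^3\leqslant k_+^{1/100}$. The bounds on the waves hold because $e^{CG\mu^2}\leqslant k_+^{1/100}$. The bound $\Gamma(-\ell)\leqslant k_+^{-\mu^3/5}$ is \eqref{budget}. For the three new phases, (b) is Proposition \ref{amplify}(i). For the old ones, we use that $\chi$ has mean zero: for $j\leqslant2$,
\[
P_jF^{(3)}=P_jF=P_j\bar F+O(k^{-\frac14}).
\]
These matrices are $O(K)$ in $C^2$, and their determinants are at least $\frac12$ by \eqref{flat} and \eqref{avdet}. So the remaining quantities in (b) are at most $K^C\leqslant G\leqslant\gamma$.

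We obtain a solution $X'$ on $I\times\Y_6$. The difference $F'-F^{(3)}$ is bounded by $M_+^Ck_+^{-1/2}$. Its derivatives of order at most $100$ are bounded by $M_+^C$, by \eqref{timeder} and Lemma \ref{wavegevrey}. By interpolation, it is at most $k_+^{-1/4}$ in $C^{20}$. All derivatives of $(\bar F_+,\eta_+)$ of order at most $20$ are bounded by $\Lambda^C$. With the choice of $\chi_1$, this gives (P2).

Finally, we define $X_+$ by setting each old phase equal to $\theta_j=k^jm_j\cdot y$. This preserves (P2)--(P4). It increases the Gevrey scale from $M_+^C$ to at most $M_+^Ck^3\leqslant\Lambda_+$, so (P1) holds. The bounds \eqref{incr} follow from \eqref{real} and the bounds on the waves.
\end{proof}

\subsection{The first prepared solution}
\begin{Proposition}\label{base}
Let $\varsigma>0$ be small. There are $R_0\geqslant2$ and an odd solution $\bar X$ on $I\times\R^3$ with $\|z_\pm\|_{C^1}\leqslant C\varsigma$ such that the following holds. For all large $\mu$, with $\log\Lambda=\mu^7$ and $\log k=\mu^{98}$, there is a $(\mu,\Lambda,k)$-prepared solution $X$ with $|X-\bar X|+|\D(X-\bar X)|\leqslant k^{-1/3}$, whose datum equals $(y,0)$ for $|y|\geqslant R_0$.
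\end{Proposition}
\begin{proof}
Choose an odd, divergence free, Gevrey-2 solution $Z$ of $\Box Z=0$, compactly supported in $y$, with
\[
Z=\big(ts,\ \tfrac12t^2s+\tfrac16s^3,\ 0\big)\quad\text{near the origin}.
\]
It is obtained by cutting off vector potentials of the Cauchy data at $t=0$. We apply the Main Energy Estimates with $d=0$, constant $\gamma$ and $F^a=\Id+\varsigma\nabla Z$. The datum is \eqref{datum}, with $X=y$ and $\cc=\varsigma Z$. All errors are $O(\varsigma^2)$. We obtain a solution $\bar X$ with $[\bar F-F^a]=O(\varsigma^2)$ in a fixed Gevrey norm, and hence with $\|z_\pm\|_{C^1}\leqslant C\varsigma$. At the origin, $B=\bar Fe_3$ satisfies
\[
B_t=\varsigma e_1+O(\varsigma^2),\qquad B_{tt}=\varsigma e_2+O(\varsigma^2).
\]

Let $(m,m')$ be a horizontal rotation of $(-e_1,e_2)$ by a small angle. For small $\delta_1>0$, let $\eta=\bar F(\Psi m'+\phi e_3)$ be the wave of $(\bar F,m)$ with the data
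\[
(\Psi,\Psi_t,\phi,\phi_t)\big|_{t=0}=(1,\delta_1,0,-1)\,\varphi(y_1)\varphi(y_2)\varphi(s).
\]
Then $\Psi_{ss}=\Psi_{tss}=0$ at the origin. Let $w$ be the unit vector near $e_2$ that is orthogonal to $\xi$ and $B$. On the line $y=0$, the first derivatives in $s$ vanish by parity, and \eqref{Wa} gives
\begin{equation}\label{axis}
(w\cdot\bar Fm')(\Psi_{tt}-\Psi_{ss})+2(w\cdot\bar F_tm')\Psi_t+2(w\cdot B_t)\phi_t=0.
\end{equation}
At the origin, $w\cdot B_t=\varsigma(m'\cdot e_1+O(\varsigma))$. For $\delta_1\leqslant\varsigma$, the intermediate value theorem gives an angle $O(\varsigma)$ for which $\Psi_{tt}=0$ there. We differentiate \eqref{axis} in $t$ and use $q=2\xi\cdot(\Psi_t\bar F_tm'+\phi_tB_t)$. For small $\delta_1$, we find that both $\Psi_{ttt}$ and $q$ equal $2\varsigma+O(\varsigma^2)$ at the origin.

As in \eqref{taylor}, there are then $T_0,c_0\in(0,1)$, depending on $\varsigma$ but not on small $\delta_1$, such that
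\[
\delta_1|t|+c_0\min\{1,|t|^3+s^4\}\leqslant1-\Psi\leqslant\tfrac32\qquad\text{for }-T_0\leqslant t\leqslant0,\ y_1=y_2=0.
\]
We replace $\bar X$ by $T_0^{-1}\bar X(T_0t,T_0y)$ and $\eta$ by $\eta(T_0t,T_0y)$, and we take $\delta_1=\delta/T_0$. All bounds on $\bar F$ and $\eta$ are independent of $\mu$, so (P3) and (P4) hold for large $\mu$.

We apply Corollary \ref{realize} with $M$ in place of $\Lambda$, $\mm_j=m$, $u_1=u_2=0$ and $u_3=M\chi_1\eta$. Here $\chi_1$ is a cut-off supported in $|(y_1,y_2)|\leqslant M^{-3}$. Condition (b) involves only $\bar F$, so $\gamma$ can be a constant independent of $\mu$. Then (P1) and (P2) follow as in Step 3 above.
\end{proof}

\subsection{The blow-up theorem}
We fix $\varsigma\ll\varepsilon$ and then a large $\mu_1$. Propositions \ref{base} and \ref{step} give $(\mu_n,\Lambda_n,k_n)$-prepared solutions $X^n$ for all $n\geqslant1$, with $\mu_{n+1}\geqslant\mu_n^{14}$. We restrict them to the leaves through $0$, and we put $X^0=\bar X$. This gives smooth solutions $z_\pm^n$ of \eqref{Els} on $I\times\R^3$.

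\smallskip

We first pass to the limit. The numbers $\ell_n$ decrease to $0$. By \eqref{incr},
\begin{equation}\label{conv}
|\nabla_y^i[F^{n+1}-F^n]|\leqslant C(i)\,k_{n+1}^{4i+1-\mu_n^3/5}\qquad\text{for }t\leqslant-\ell_n.
\end{equation}
This is summable in $n$ for every $i$. Hence the data of $X^n$ converge in $C^\infty$. They equal $(y,0)$ for $|y|\geqslant R_0$, and the maps $X^n(-1)$ preserve volume. Therefore $z_\pm^n(-1)$ converge in $C_c^\infty$. On each interval $[-1,t_0]$ with $t_0<0$, the gradients $\nabla z_\pm^n$ are uniformly bounded. By the standard energy estimates, $z_\pm^n$ converge there in $H^\infty$. The limit $z_\pm$ is a smooth solution on $[-1,0)$ with compactly supported data.

\smallskip

Next, we bound its amplitude. By (P2), we have $|\nabla z_\pm^n|\leqslant M_n^4$. Since $z_\pm^n\circ X^n=L_\pm X^n\mp e_3$, Proposition \ref{base} and \eqref{incr} give
\[
\|z_\pm^n-z_\pm^{n-1}\|_{L^\infty}\leqslant CM_n^4k_n^{-\frac13},\qquad\|z_\pm^n-z_\pm^{n-1}\|_{C^\lambda}\leqslant CM_n^4k_n^{-\frac{1-\lambda}3}.
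\]
We recall that $\log M_n=\mu_n^6$ and $\log k_n\geqslant\mu_n^{98}$. Thus, for large $\mu_1$, we have $\|z_\pm(t)\|_{C^\lambda}\leqslant\varepsilon$ on $[-1,0)$.

\smallskip

We now show that the vorticity and the current are unbounded. Fix $n$ and omit it from the notation. On the line $y_1=y_2=0$, we have $\omega=0$, and $\widetilde F=\bar F+M\eta\otimes m$ satisfies
\[
(\D\widetilde F)\widetilde F^{-1}=(\D\bar F)\bar F^{-1}+M\,a\otimes\xi,\qquad a=\bar F\,\D(\bar F^{-1}\eta),
\]
where $\D$ is either $\D_t$ or $\D_s$. Here $a\cdot\xi=0$ and $a\cdot\bar F^{-T}m'=\D\Psi$. So the antisymmetric part of this matrix has size at least $K^{-C}M|\D\Psi|-K^C$.

By (P3) and (P4), we have $\Phi(-\ell,0)\leqslant K^C\ell$, while $\Phi(-1,0)$ and $\Phi(-\ell,1)$ are at least $K^{-1}$. By the mean value theorem, the region $t\leqslant-\ell$ contains a point with $|\Psi_t|\geqslant(2K)^{-1}$ and a point with $|\Psi_s|\geqslant(2K)^{-1}$. By (P2) and \eqref{conv}, in this region the deformation gradient of the limit differs from $\widetilde F$ by at most $Ck^{-1/4}$ in $C^1$. Hence
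\[
\sup_{t\leqslant-\ell_n}\|\curl v(t)\|_{L^\infty}\geqslant M_n^{\frac12},\qquad\sup_{t\leqslant-\ell_n}\|\curl b(t)\|_{L^\infty}\geqslant M_n^{\frac12}.
\]
Since $M_n\to\infty$ and the solution is smooth on $[-1,0)$, both norms have upper limit $+\infty$ as $t\to0$.

\smallskip

Finally, for $R\geqslant1$ the functions $z_\pm(t/R-1,x/R)$ solve \eqref{Els} with lifespan $T_*=R$, and they obey the same $C^\lambda$ bound. As $R\to\infty$, the $C^N$ norms of their data tend to $\|z_\pm(-1)\|_{L^\infty}$. We run the argument with $\varepsilon/2$ in place of $\varepsilon$ and take $R$ large. This completes the proof of the Blow-up Theorem.

\end{document}
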